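\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{example}[theorem]{\bf Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

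\begin{document}
\title{Monomial rigidity of arbitrary Reinhardt domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the holomorphic equivalence problem for Reinhardt domains. Any two biholomorphic Reinhardt domains in $\C^n$ are equivalent under a Laurent monomial map, with no assumption of boundedness, hyperbolicity or pseudoconvexity. This was known for hyperbolic domains, for $n\le 2$, and for some special families. It follows that any two effective actions of the compact $n$-torus by biholomorphisms of a connected $n$-dimensional Stein manifold have conjugate images.
\end{abstract}
\maketitle

\section{Introduction and Main results}

A domain with rotational symmetry tends to determine the coordinates in which the rotations are linear. Reinhardt \cite{Re} and Thullen \cite{Th} found the first instances of this in $\C^2$. Braun, Kaup and Upmeier \cite{BKU} showed that biholomorphic bounded circular domains containing the origin are linearly equivalent. For bounded Reinhardt domains containing the origin, Sunada \cite{Su} showed that it suffices to permute and dilate the coordinates.

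These theorems depend on the automorphism group being a Lie group with compact isotropy, which can fail for unbounded domains. We show that for Reinhardt domains the conclusion survives:
\begin{quote}
\emph{In every dimension, the complex structure of a Reinhardt domain determines the domain up to a monomial change of coordinates.}
\end{quote}

\begin{definition}
A \emph{Reinhardt domain} is a connected open set $D\subseteq\C^n$ invariant under the group $\T^n$ of coordinate rotations. A \emph{monomial map} is a map
\[
z\longmapsto(c_1z^{\alpha_1},\dots,c_nz^{\alpha_n}),\qquad c_i\in\C^*,\quad(\alpha_1,\dots,\alpha_n)\in GL(n,\Z).
\]
Two Reinhardt domains are \emph{algebraically equivalent} if a monomial map defines a biholomorphism between them.
\end{definition}

Shimizu \cite{Sh1} proved that biholomorphic bounded Reinhardt domains are algebraically equivalent, and Kruzhilin \cite{Kr} proved this for Kobayashi hyperbolic ones. The following question goes back at least to Shimizu's paper \cite{Sh2} of 1991.

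\medskip
\noindent\textbf{Problem.} Are any two biholomorphic Reinhardt domains algebraically equivalent?
\medskip

Soldatkin \cite{So} answered it affirmatively for $n=2$. In higher dimensions, Shimizu \cite{Sh3} treated a basic class of unbounded domains and related the problem to the conjugacy of torus actions. Recently Hayashida, Kamimoto and Ninh \cite{HKN}, using a theorem of Yamamori, treated certain horn-shaped domains with finite-dimensional Bergman space. To our knowledge the problem has remained open for every $n\ge3$, even for pseudoconvex domains.

\medskip
\noindent\textbf{Theorem A} (Theorem~\ref{main} below). \textit{Two Reinhardt domains in $\C^n$ are biholomorphic if and only if they are algebraically equivalent. If one of them contains the origin, the equivalence can be realized by permuting and dilating the coordinates.}
\medskip

A given biholomorphism $f$ may be far from monomial, and the task is to replace it. Our starting point is the method of Ahmed, Das and Sahu \cite{ADS} for monomial varieties in the ball. They show that an equivalence fixes the centre and is therefore linear. They then regard it as a second maximal torus in a compact symmetry group, and conjugate the two tori to obtain a permutation. Conjugacy of tori also underlies \cite{Su,Sh1}.

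We too compare the standard torus with its pull-back under $f$. Here no compact group, and in general no finite-dimensional Lie group, contains both. We therefore work with the orbits of the group $G$ that they generate on the envelope of holomorphy. Since the domain is a union of orbits, it suffices to find a monomial map that moves every orbit as $f$ does. The centre is replaced by the smallest invariant coordinate stratum. For a suitable $f$, the orbits on this stratum are flat in logarithmic coordinates, and $f$ is linear in the normal directions. The normal part is finally replaced by a permutation matrix with monomial entries.

Several tools come from elsewhere. Laurent expansion of vector fields is used in \cite{Su,Sh1,Kr}, and for toric varieties in \cite{De}. The conormal coordinates in Proposition~\ref{curved} are modelled on the moment coordinates of \cite{Gu}. Moving a centre by composing rotations resembles the disc trick of \cite{DRS}. Invariant lengths of homology classes appear in \cite{Be}, and the scaling limit in Lemma~\ref{linear} is a standard device.

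Combined with a theorem of Barrett, Bedford and Dadok \cite{BBD}, Theorem~A also settles the conjugacy problem.

\medskip
\noindent\textbf{Theorem B} (Theorem~\ref{conj} below). \textit{Let $M$ be a connected Stein manifold of dimension $n$, or a Reinhardt domain in $\C^n$. Any two effective continuous actions of $\T^n$ on $M$ by biholomorphisms have conjugate images in $\Aut(M)$.}
\medskip

Section~2 studies the orbits of two tori on a pseudoconvex Reinhardt domain. Section~3 deduces Theorems~A and~B.

\section{A rigidity result on pairs of torus actions}

Let $X\subseteq\C^n$ be a pseudoconvex Reinhardt domain. Order the coordinates so that $X$ meets $\{z_j=0\}$ exactly for $j\le k$. Put $m=n-k$ and $w=(z_{k+1},\dots,z_n)$, and write exponents as $\alpha=(a,b)\in\Z^k\times\Z^m$. Let
\[
X^*=X\cap(\C^*)^n,\qquad \Log z=(\log|z_j|)_j,\qquad B=\{w:(0,w)\in X\}.
\]
We use the following facts from \cite[Chapter~1]{JP}. The set $\Omega=\Log X^*$ is convex. For $j\le k$, the domain $X$ is stable under multiplication of $z_j$ by numbers of modulus at most one. Holomorphic functions on $X$ have normally convergent Laurent series, with $a\ge0$. In particular $X$ deformation retracts onto $\{0\}\times B$, which has the homotopy type of $\T^m$, so $k$ and $m$ are biholomorphic invariants.

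The \emph{strata} of $X$ are the sets $X_I=\{z\in X:z_j=0\text{ for }j\in I\}$ with $I\subseteq\{1,\dots,k\}$. A torus orbit is a set of uniqueness in the smallest stratum containing it. Hence every $\T^n$-invariant closed analytic subset is a union of strata.

Fix a biholomorphism $f:X\to X'$ onto another pseudoconvex Reinhardt domain. Let $T=\T^n$ and $T'=f^{-1}\T^nf$, with Lie algebras $\ft,\ft'$, and let $G\subseteq\Aut(X)$ be the group they generate. Other primed objects refer to $f^{-1}$; thus $G'=fGf^{-1}$. As $G$ is path connected, it preserves each irreducible component of an invariant analytic set. So $f$ maps $G$-invariant strata onto strata. Also, an orbit contained in a coordinate hyperplane $H$ lies in a proper invariant stratum, namely a component of $\bigcap_{g\in G}gH$.

We identify a holomorphic vector field with the real field having the same flow. By the orbit theorem \cite{Na,Sus}, the orbits of a family of real-analytic vector fields are connected immersed analytic submanifolds, and their tangent spaces are the values of the Lie algebra generated by the family. By uniqueness of trajectories, a smooth, possibly time-dependent, field tangent to all the orbits preserves each of them.

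A vector $\xi=(\xi^j)\in\C^n$ also denotes the field $\sum\xi^jz_j\partial/\partial z_j$, so that $\ft=i\R^n$. We write $\alpha(\xi)=\sum\alpha_j\xi^j$, and $e_j$ for the standard basis vectors. To a triple $\rho=(\alpha;\xi,\eta)\in\Z^n\times\C^n\times\C^n$ we attach the fields
\[
Y_\theta=e^{i\theta}z^\alpha\xi+e^{-i\theta}z^{-\alpha}\bar\eta,\qquad\theta\in\R.
\]

\begin{definition}
Let $\fg$ be the real Lie algebra generated by $\ft$ and the fields of the triples $(\alpha;\xi_\alpha,\overline{\xi_{-\alpha}})$, where $\sum_\alpha z^\alpha\xi_\alpha$ runs through $\ft'$. A triple $(\alpha;\xi,\eta)$ whose fields lie in $\fg$ is a \emph{root of weight $\alpha$}.
\end{definition}

Roots are stable under multiplication of $(\xi,\eta)$ by complex scalars, under the conjugation $\bar\rho=(-\alpha;\bar\eta,\bar\xi)$, and under the bracket
\begin{equation}\label{bracket}
[(\alpha;\xi,\eta),(\beta;\tilde\xi,\tilde\eta)]=\big(\alpha+\beta;\ \beta(\xi)\tilde\xi-\alpha(\tilde\xi)\xi,\ \alpha(\tilde\eta)\eta-\beta(\eta)\tilde\eta\big).
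\end{equation}
For the last assertion, average $[Y_{\theta+\phi},\tilde Y_{-\phi}]$ over $\phi\in\{0,\pi/2\}$. The fields of roots span $\fg$.

These fields are holomorphic on $X$. So if $\xi\ne0$ and $\alpha_j<0$ for some $j\le k$, then $\alpha_j=-1$, $\xi\in\C e_j$, and the other entries of $a$ are nonnegative. The same holds for $(-\alpha,\eta)$. In particular,
\begin{equation}\label{types}
\xi\ne0\text{ and }\eta\neq0\quad\Longrightarrow\quad a\in\{0,\ \pm e_j,\ e_i-e_j\}.
\end{equation}

The generators of $\fg$ coming from $V\in\ft'$ are real weighted averages of $T$-translates of $V$, so $\fg$ is tangent to the $G$-orbits. Conversely, $V$ is a convergent sum of elements of $\fg$. Hence \emph{the orbits of $\fg$ in $X$ are the orbits of $G$}. The same argument applies whenever these fields lift or project $T$-equivariantly to another manifold: the orbits of $\fg$ there are those of $\ft\cup\ft'$.

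The fields in $\fg$ are also defined on all of $(\C^*)^n$. Their orbits there have the form $\Log^{-1}(S)$, and we call the submanifolds $S\subseteq\R^n$ \emph{leaves}. At $z=e^{x+iy}$ we have $d\Log(Y_\theta)=\re\big(e^{i(\theta+\alpha(y))}v_\rho(x)\big)$, where
\[
v_\rho(x)=e^{\alpha(x)}\xi+e^{-\alpha(x)}\eta.
\]
Thus $T_xS\otimes\C$ is spanned by the vectors $v_\rho(x)$.

The fields in $\fg$ need not be complete. The next two lemmas record what they inherit from the completeness of $\ft$ and $\ft'$.

\begin{lemma}\label{saturated}
The set $\Omega$ is a union of leaves.
\end{lemma}
\begin{proof}
Otherwise a trajectory $\gamma$ in $(\C^*)^n$ of some $Y\in\fg$ lies in $X$ for $0\le t<t_0$ and reaches $\partial X$ at time $t_0$. A supporting hyperplane of $\Omega$ gives a function $\psi=\sum\ell_j\log|z_j|-c$ with $\psi<0$ on $X^*$, $\psi(\gamma(t_0))=0$, and $\ell_j\ge0$ for $j\le k$.

Let $\phi$ be a holomorphic map of the unit disc into $X$ with $\phi(0)\in X^*$. If $\phi_j(\lambda)=0$ and $\ell_j>0$, divide $\phi_j$ by a Blaschke factor; the maximum principle gives $\psi(\phi(0))\le\ell_j\log|\lambda|$. So when $|\psi(\phi(0))|$ is small, $\psi\circ\phi$ is harmonic and negative on the disc of radius $1/2$. Harnack's inequality then yields
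\[
|d\psi_p(v)|\le4|\psi(p)|\operatorname{Kob}_X(p;v)\qquad\text{when $|\psi(p)|$ is small},
\]
where $\operatorname{Kob}_X$ is the Kobayashi--Royden pseudometric. The lift of $Y$ to $TX$ preserves $G$-orbits, so $\operatorname{Kob}_X(\gamma;\dot\gamma)$ is constant. Therefore $\log|\psi\circ\gamma|$ has bounded derivative near $t_0$, a contradiction.
\end{proof}

\begin{lemma}\label{escape}
Let $\cY$ be a connected complex $T$-manifold, and let $\Phi:X^*\to\cY$ be an open equivariant holomorphic map under which every field in $\ft'$ projects to a holomorphic field on $\cY$. Let $h$ be meromorphic on $\cY$, and suppose that $h\circ\Phi$ extends holomorphically to $X$. Then no $\fg$-orbit meeting $\Phi(X^*)$ contains a point at which $h$ tends to $\infty$.
\end{lemma}
\begin{proof}
Such a point would be $\hat g(\Phi(p))$, where $p\in X^*$ and $\hat g$ is a composition of local flows of projected fields from $\ft\cup\ft'$. Let $g\in G$ be the corresponding composition on $X$. Coordinate hyperplanes have real codimension two, so for almost every $q$ near $p$ the broken trajectory from $q$ to $g(q)$ stays in $X^*$. For these $q$ we have $h(\hat g(\Phi(q)))=(h\circ\Phi)(g(q))$. As $q\to p$, the left side tends to $\infty$ and the right side stays bounded.
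\end{proof}

We combine this lemma with an elementary observation.
\begin{itemize}
\item[(R)] The fields $(e^{i\theta}Ah^2+e^{-i\theta}A')\,\partial/\partial h$, $\theta\in\R$, span the real tangent plane of $\PP^1$ at each point of the discs $\{|A||h|^2<|A'|\}$ and $\{|A||h|^2>|A'|\}$. So every point of the first disc is in the orbit of $0$, and every point of the second is in the orbit of $\infty$.
\end{itemize}

\subsection{Rigidity of the leaves}
Fix a leaf $S$, and put
\[
E_S=\bigcap_{x\in S}T_xS,\qquad F=E_S\otimes\C,\qquad\Lambda_S=\{\alpha\in\Z^n:\alpha\text{ is constant on }S\}.
\]
For a root $(\alpha;\xi,\eta)$ we have $\xi\in F$ if and only if $\eta\in F$.

\begin{definition}
A root is \emph{active} on $S$ if $\xi\notin F$. It is \emph{curved} on $S$ if it is active and $\alpha\notin\Lambda_S$.
\end{definition}

If $\rho$ is not curved, then $v_\rho(x)\in F$ on $S$. We also have
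\begin{align}
&\rho\text{ active}\quad\Longrightarrow\quad\alpha(F)=0,\label{killF}\\
&\lambda\in\Lambda_S,\ \lambda(\xi)\ne0\quad\Longrightarrow\quad\lambda(\eta)\ne0,\ \alpha\in\Lambda_S.\label{const}
\end{align}
Indeed, $S$ is locally invariant under translation along any $e\in E_S$, so $v_\rho(x+te)\in T_xS\otimes\C$ for small $t$. If $\alpha(e)\ne0$, this forces $\xi\in F$. The second implication follows from $\lambda(v_\rho)=0$ on $S$.

\begin{proposition}\label{curved}
Every curved root has $a\ne0$.
\end{proposition}
\begin{proof}
Let $N=\{(x,\nu):x\in S,\ \nu\in N_x=(T_xS)^\perp\}$ be the conormal bundle, a connected analytic manifold. Let $U=E_S^\perp$.

\emph{Step 1: the map $\nu:N\to U$ is a submersion at some point.}
Let $C\subseteq U$ be the real span of the weights of curved roots. Differentiating $v_\rho$ shows that the second fundamental form of $S$ satisfies
\begin{equation}\label{second}
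\mathrm{II}_\nu(e,v_\rho)=2\alpha(e)e^{\alpha(x)}\nu(\xi),\qquad e\in T_xS.
\end{equation}
Hence $W_x=T_xS\cap C^\perp$ lies in its kernel. On the open set where $\dim W_x$ is minimal, the derivatives of a section of $W$ are therefore tangent to $S$, and they also lie in $C^\perp$. So $W$ is locally constant there, and $W_x\subseteq E_S$ by analyticity. Equivalently, $N_x+C=U$.

Choose finitely many curved roots whose weights span $C$. At a generic point of $N$ they all have $\nu(\xi)\ne0$. Along a curve in $N$ we have $\dot\nu|_{T_xS}=-\mathrm{II}_\nu(\dot x,\cdot)$. Taking for $\dot x$ the real and imaginary parts of $v_\rho$, we see from \eqref{second} that the image of $d\nu$ contains $N_x+C=U$.

\emph{Step 2: divisors.}
By Step~1, a rational identity in $\nu$ that holds on $N$ holds on $U$. For a curved root, $\nu(v_\rho)=0$ reads
\begin{equation}\label{ratio}
e^{2\alpha(x)}=-\nu(\eta)/\nu(\xi).
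\end{equation}
This function is nonconstant, so $\xi$ and $\eta$ define distinct points $[\xi],[\eta]$ of $\PP(\C^n/F)$. Let $\Gamma\subseteq\Z^n$ be generated by $\Lambda_S$ and the weights of curved roots; it annihilates $F$. For $\gamma\in\Gamma$ there is a unique rational function $r_\gamma$ on $U$ with $e^{2\gamma(x)}=r_\gamma(\nu)$. Its divisor is an integer combination of points of $\PP(\C^n/F)$, and vanishes exactly when $\gamma\in\Lambda_S$. For a curved root, $\dv r_\alpha=[\eta]-[\xi]$.

Apply $\nu(v)=0$ to the bracket \eqref{bracket} of two curved roots. Using \eqref{ratio}, we get
\[
\frac{\beta(\xi)}{\nu(\xi)}-\frac{\beta(\eta)}{\nu(\eta)}=\frac{\alpha(\tilde\xi)}{\nu(\tilde\xi)}-\frac{\alpha(\tilde\eta)}{\nu(\tilde\eta)}.
\]
Compare the poles along $\nu(\xi)=0$. We find that $\beta(\xi)$ equals $\alpha(\xi)$ if $[\xi]=[\tilde\xi]$, equals $-\alpha(\xi)$ if $[\xi]=[\tilde\eta]$, and vanishes otherwise. Together with \eqref{const}, this gives for every curved root
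\begin{equation}\label{residue}
\gamma(\xi)=-\alpha(\xi)\,\ord_{[\xi]}r_\gamma,\qquad\gamma\in\Gamma.
\end{equation}

\emph{Step 3: a projective quotient.}
Fix a curved root $\rho_0=(\alpha_0;\xi_0,\eta_0)$. Form the graph whose edges are the pairs $\{[\xi],[\eta]\}$ of curved roots, and let $P$ be the vertex set of the component of $p_0=[\xi_0]$. For $p\in P$ choose $\gamma_p\in\Gamma$ with $\dv r_{\gamma_p}=p-p_0$, and $\gamma_{p_0}=0$. The other $\gamma_p$ are independent modulo $\Lambda_S$, so $P$ is finite. Let $\tau$ be the tuple of monomials given by a basis of $\Lambda_S$, and write $z^\lambda=\tau^\lambda$ for $\lambda\in\Lambda_S$. Put $u_p=z^{\gamma_p}$ and
\[
\Phi=(\tau,[u_p]_{p\in P}):X^*\longrightarrow\cY=\tau(X^*)\times\PP(\C^P).
\]
This map is open. For every root, the field $z^\alpha\xi$ projects to $\cY$, as follows.
\begin{itemize}
\item If the root is inactive, the projection is zero.
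\item If $\alpha\in\Lambda_S$, it is $\tau^\alpha$ times a diagonal linear field in $(\tau,u)$.
\item If the root is curved, put $p=[\xi]$ and $q=[\eta]$. By \eqref{residue}, the projection is zero when $p\notin P$. When $p\in P$, we have $z^\alpha=\tau^\lambda u_q/u_p$ for some $\lambda$, and the projection is $-\alpha(\xi)\tau^\lambda u_q\,\partial/\partial u_p$.
\end{itemize}
Summing Laurent series, we see that $\ft'$ projects to holomorphic fields on $\cY$.

\emph{Step 4.} Suppose that $\rho_0$ has $a=0$. Put $A=\alpha_0(\xi_0)$ and $A'=\alpha_0(\bar\eta_0)$. By \eqref{residue}, a curved root with $\alpha_0(\xi)\neq0$ has $[\xi]\in\{[\xi_0],[\eta_0]\}$. So if $A=A'=0$, then $\alpha_0$ annihilates $\xi$, and by conjugation $\eta$, for every curved root. It then annihilates every $v_\rho$ on $S$, contrary to $\alpha_0\notin\Lambda_S$. Hence $(A,A')\ne(0,0)$.

Write $z^{\alpha_0}=h\circ\Phi$ with $h=\tau^\lambda u_q/u_p$. The fields of $\rho_0$ fix $\tau$, act linearly on $(u_p,u_q)$, and act on $h$ as in (R). Starting from a point of $\Phi(X^*)$ with $|A||h|^2\ne|A'|$, they reach a point where $h$ or $1/h$ tends to $\infty$. But $z^{\alpha_0}$ and $z^{-\alpha_0}$ are both holomorphic on $X$. This contradicts Lemma~\ref{escape}.
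\end{proof}

A \emph{translation root at $j$} is a root $(\alpha;e_j,\eta)$ with $a=-e_j$. An active translation root allows us to move $T'$ so that it shares an invariant stratum with $T$.

\begin{proposition}\label{centre}
Suppose that some translation root is active on some leaf $S$. Then there is $g\in G$ such that $gT'g^{-1}$ preserves a proper stratum of $X$.
\end{proposition}
\begin{proof}
Let $J$ be the set of indices at which there is an active translation root. After multiplying each $z_j$, $j\in J$, by a monomial in $w$, we may assume that there are active roots $\rho_j=(-e_j;e_j,\eta_j)$. By \eqref{killF}, the coordinates indexed by $J$ vanish on $F$. Let $\Lambda=\Lambda_S\cap(\{0\}\times\Z^m)$, and let $\tau=(\tau_1,\dots,\tau_l)$ now be the monomials given by a basis of $\Lambda$. Inactive roots annihilate $z_J$ and $\tau$. By \eqref{const}, roots with $a\ne0$ annihilate $\tau$, because one of $\xi,\eta$ lies in $\C^k\times\{0\}$. We examine the active roots using \eqref{types}.

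(a) If $a=0$, then $b\in\Lambda$ by Proposition~\ref{curved}.

(b) Let $\rho=(-e_j+b;e_j,\eta)$ be active, so $j\in J$. The root $[\rho,\bar\rho_j]$ has weight $b$ and last entry $-\eta-\eta^je_j$. If this entry were in $F$, its $j$th coordinate would give $\eta^j=0$, and then $\eta\in F$. So the bracket is active, and $b\in\Lambda$ by (a). Roots with $a=e_j$ are conjugates of these, up to scalars.

(c) Let $\rho=(\alpha;e_j,ce_i)$ be active, with $\alpha=e_i-e_j+b$ and $i\ne j$. If $i\in J$, then
\begin{equation}\label{mix}
[\rho_i,\rho]=\big(-e_j+b;\ e_j,\ -c\eta_i-c\,\alpha(\eta_i)e_i\big),
\end{equation}
so $j\in J$ and $b\in\Lambda$. By conjugation, $j\in J$ implies $i\in J$.

Consequently $\fg$ and $\ft'$ project under $(z_J,\tau)$ to $\C^J\times R$, where $R=\tau(X)$, and further to $R$. There are two cases.

\textbf{Case I.} \emph{Every active translation root has $\eta^i=0$ for all $i\in J$.}
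Then the projected fields are affine in $z_J$, and they include $e^{i\theta}\partial/\partial z_j$ for $j\in J$. The image of $X$ is a union of orbits, so it is all of $\C^J\times R$. Thus $G$ acts on $\C^J\times R$ by maps that are affine on the fibres over $R$.

Let $K\subseteq T$ and $K'\subseteq T'$ be the subtori rotating the first $k$ coordinates of $X$ and of $X'$. Clearly $K$ acts trivially on $R$. The group $K'$ fixes pointwise the deformation retract $f^{-1}(\{0\}\times B')$. The holomorphic form $\bigwedge_i d\tau_i/\tau_i$ has nonzero cohomology class, so it does not vanish identically on this retract. The image of the retract in $R$ therefore has interior, and $K'$ acts trivially on $R$ as well.

Consider a $K'$-invariant holomorphic function on $\C^J\times R$ that is affine in $z_J$. Its Fourier components under $T'$ have the same two properties. Viewed on $X'$, a nonzero component is a multiple of a monomial in the last $m$ coordinates. It therefore has no zeros, and so is independent of $z_J$. In particular the $K'$-average of $z_J$ depends only on $\tau$, so $K'$ has at most one fixed point in each fibre. Let $\sigma$ be the average over $K'$ of the images of the zero section. Its graph is then the fixed set of $K'$, and is $T'$-invariant.

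The group $G_0$ generated by $K$ and $K'$ acts affinely on the space of sections, and it contains the scalar rotations $R_\theta$. If $s=g(0)$ with $g\in G_0$, then $gR_\theta g^{-1}R_{-\theta}$ is translation by $(1-e^{i\theta})s$. Hence $G_0$ contains the translations by the complex span of $G_0(0)$. The weights of $K'$ on the affine functions on a fibre are independent of the fibre, so $\sigma$ is also the average over a finite subgroup of $K'$. Thus $\sigma$ belongs to that span. If $g\in G_0$ acts as translation by $-\sigma$, then $gT'g^{-1}$ preserves $X_J$.

\textbf{Case II.} \emph{Some active translation root, say at $i$, has $J_0=\{j\in J:\eta^j\ne0\}$ nonempty.}
For any two active translation roots, at $i$ and $j$ with last entries $\eta$ and $\tilde\eta$, the middle entry of the bracket is zero. Its last entry therefore lies in $F$:
\begin{equation}\label{parallel}
\eta^j\tilde\eta-\tilde\eta^i\eta\in F.
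\end{equation}
Take the given root as the first one, and let $j\in J_0$. Since $\tilde\eta\notin F$, we get $\tilde\eta^i\ne0$. So $\tilde\eta$ is a nonzero multiple of $\eta$ on $J$, and the $i$th coordinate gives $\eta^j=\eta^i$. Thus the last entry of any translation root at an index of $J_0$ equals a constant $\kappa\ne0$ on $J_0$, depending on the root, and vanishes on $J\setminus J_0$. By \eqref{parallel} again, the last entry of a translation root at an index of $J\setminus J_0$ vanishes on $J_0$.

No root of type (c) has $i\in J_0$ and $j\notin J_0$, since the last entry of \eqref{mix} would have $i$th coordinate $-2c\kappa\neq0$. By conjugation, none has $j\in J_0$ and $i\notin J_0$.

Put $\zeta=z_{J_0}$, $r=|J_0|$ and $\cE=\sum\zeta_i\partial/\partial\zeta_i$. We have shown that $\fg$ and $\ft'$ project under $(\zeta,\tau)$ to holomorphic fields on $\PP^r\times R$. A translation root at $j\in J_0$ gives the fields
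\[
e^{i\theta}\tau^\lambda\,\partial/\partial\zeta_j+e^{-i\theta}\bar\kappa\,\tau^{-\lambda}\zeta_j\cE .
\]
For $p\in X^*$, let $O\subseteq\PP^1$ be the orbit of $\zeta_j(p)$ under all translation roots at $j$, with $\tau=\tau(p)$ fixed. By Lemma~\ref{escape}, $\infty\notin O$. By (R), for each such root $O$ lies in the closed disc of radius $|\tau^\lambda||\kappa|^{-1/2}$. This holds for all $p$ in an open set, so $\zeta_j(p)$ lies in the open disc, and $O$ contains the open disc. The radius is thus independent of the root. Comparison with $\rho_j$ gives $\lambda=0$ and determines $|\kappa|$. The boundary circle is invariant, which forces $\kappa<0$.

After dilating the $\zeta_j$ we have $\kappa=-1$. The projections of the roots of degree $\pm1$ in $\zeta$ then span
\[
\mathfrak p=\Big\{\sum_jc_j\,\partial/\partial\zeta_j-\Big(\sum_j\bar c_j\zeta_j\Big)\cE:\ c\in\C^r\Big\}.
\]
A field of any other root acts on $\zeta$ as $\dot\zeta=M(\tau)\zeta$. Its brackets with $\mathfrak p$ lie in $\mathfrak p$, so $M$ is constant and skew-Hermitian. Hence $G$ acts on $\zeta$ through automorphisms of the unit ball, and it is transitive on the ball because of $\mathfrak p$. The compact group $T'$ has a fixed point in the ball, by Cartan's fixed point theorem. If $g\in G$ moves this point to $0$, then $gT'g^{-1}$ preserves $X_{J_0}$.
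\end{proof}

\subsection{Rigidity of reduced biholomorphisms}

\begin{definition}
We call $f$ \emph{reduced} if there is no $g\in G$ for which $T$ and $gT'g^{-1}$ have a common invariant closed analytic subset other than $\emptyset$ and $X$.
\end{definition}

If $f$ is reduced, so is $f^{-1}$. We can now prove the main result of this section.

\begin{theorem}\label{reduced}
Let $f$ be reduced. Then $X=\C^k\times B$, $X'=\C^k\times B'$, and the $G$-orbits are invariant under translations of $\C^k$. Write the last $m$ components of $f(0,w)$ as $w^{b_i}e^{h_i(w)}$, and let $c_i$ be the real part of the constant Laurent coefficient of $h_i$. Then
\[
\mu(z)=(z_1,\dots,z_k,e^{c_1}w^{b_1},\dots,e^{c_m}w^{b_m})
\]
is a monomial biholomorphism of $X$ onto $X'$, and $\mu(z)\in f(Gz)$ for all $z\in X$.
\end{theorem}
\begin{proof}
\emph{Step 1: the product structure.}
Fix a leaf $S$, and let $I=\{j\le k:e_j\notin E_S\}$. A root with $\xi\ne0$ and $\alpha_j=-1$ for some $j\in I$ is active. By Proposition~\ref{centre} and \eqref{types}, it has $a=e_i-e_j$, and $i\in I$ because $\eta\notin F$. So $\fg$ is tangent to $X_I$, and this stratum is $G$-invariant. Hence $I=\emptyset$.

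All leaves are therefore invariant under $\R^k$. By Lemma~\ref{saturated} so is $\Omega$, and $X=\C^k\times B$. No $G$-orbit lies in a coordinate hyperplane, so each meets $X^*$ in a dense open subset. The fields $e^{i\theta}\partial/\partial z_j$, $j\le k$, are tangent to the orbit there, hence everywhere. This gives the translation invariance. It also shows that each orbit meets $X^*$ in a connected set, so orbits correspond bijectively to leaves in $\Omega$. The same holds for $X'$.

\emph{Step 2: the leaves are flat.}
Roots with $a\ne0$ are now inactive on every leaf. By Proposition~\ref{curved}, no leaf has a curved root. So a leaf $S\ni x$ is open in the affine space $L=x+E_S$, and $L$ is a union of leaves by analyticity. Let $\Sigma\subset L$ be the closed analytic set of points whose leaves have smaller dimension. Then $S$ is a component of $L\setminus\Sigma$. We claim that
\begin{equation}\label{hull}
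S=(\conv S)\setminus\Sigma.
\end{equation}

Let $y\in\Sigma$ have leaf $S_y$. Some $\alpha\in\Z^n$ is constant on $S_y$ but not on $L$. Otherwise each root would either have weight constant on $L$ or be inactive on $S_y$, and every $v_\rho(x)$ would lie in $T_yS_y\otimes\C$. For each $\alpha$ not constant on $L$, fix a root $\rho$ with $\alpha(v_\rho(x))\ne0$. The equation $\alpha(v_\rho(y))=0$ defines a hyperplane of $L$ or the empty set. So countably many hyperplanes cover $\Sigma$. Those contained in $\Sigma$ miss the connected set $S$, and hence miss $\conv S$. The others meet $\Sigma$ in sets of codimension at least two in $L$. Thus $(\conv S)\setminus\Sigma$ is connected, which proves \eqref{hull}.

\emph{Step 3: averaging.}
We now drop the factor $\R^k$ from $\Omega$ and from the leaves. The matrix $(b_i)$ describes $f$ on fundamental groups, so it is unimodular, and a monomial change in $X'$ makes it the identity. For a leaf $S\subseteq\Omega$, let $S'\subseteq\Omega'$ be the leaf corresponding to it under $f$, and let $L,L'$ be their affine spans.

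If $\Log w=x\in S$, then $x+\re h(w)\in S'$. Averaging over this torus gives $x+c\in\conv S'$. Similarly $f^{-1}$ gives a vector $c'$, independent of the leaf, with $S'+c'\subseteq\conv S$. Comparing dimensions, we get $L+c=L'$ for every leaf in $\Omega$.

Let $S_1'$ be the leaf of $x+c\in\Omega'$, and let $S_1$ correspond to it. Then $x\in L_1'-c=L_1$, so $S\subseteq L_1$ and $\dim S_1'\ge\dim S'$. By \eqref{hull}, $x+c\in S'$. Thus
\[
S+c\subseteq S',\qquad\text{and likewise}\qquad S'+c'\subseteq S.
\]
In particular $\mu(z)\in f(Gz)$.

\emph{Step 4: surjectivity.}
Put $d=c+c'$, so that $S+d\subseteq S$ for every leaf in $\Omega$. It suffices to prove $\Omega+d=\Omega$, since then $\Omega'\subseteq\Omega+c$. If this fails, some linear form $\ell$ that is bounded above on $\Omega$ has $\ell(d)\ne0$.

For $\gamma\in\Z^m=\pi_1(X)$, let $\mathcal L_\gamma(x)$ be the infimum of the Kobayashi lengths of loops in the class $\gamma$ based at a point $(0,w)$ with $\Log w=x$. The group $G$ acts isometrically, and trivially on $\pi_1(X)$, so $\mathcal L_\gamma$ is constant on leaves. By Dirichlet's theorem there are $\gamma_\nu=t_\nu d+\varepsilon_\nu\in\Z^m$ with $t_\nu\to\infty$ and $\varepsilon_\nu\to0$.

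The cover $\Omega+i\R^m$ of $B$ contains the half-plane $\{x+\lambda d:\re\lambda>0\}$, and $\Omega$ contains balls of a fixed radius about the points $x+jd$, $j\ge1$. Hence, for a constant $C$,
\[
\mathcal L_{\gamma_\nu}(x)=\mathcal L_{\gamma_\nu}(x+jd)\le 2\pi t_\nu/j+C|\varepsilon_\nu|.
\]
Letting $j\to\infty$ shows that $\mathcal L_{\gamma_\nu}(x)\to0$. On the other hand, $\ell(\log w)$ maps the universal cover of $X$ holomorphically into a left half-plane. So $\mathcal L_{\gamma_\nu}(x)$ is at least the Poincar\'e distance between $\ell(x)$ and $\ell(x)+2\pi i\,\ell(\gamma_\nu)$, which tends to infinity. This contradiction finishes the proof.
\end{proof}

\section{A classification of Reinhardt domains up to biholomorphism}

We first pass from reduced biholomorphisms to general ones, and then apply the classification to torus actions.

\subsection{On Reinhardt domains}
We keep the notation of Section~2. Along an invariant stratum, $f$ can be linearized without changing the image of any orbit.

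\begin{lemma}\label{linear}
Let $X_I$ be $G$-invariant, with $f(X_I)=X'_{I'}$. Let $\delta_t$ and $\delta_t'$ multiply by $t$ the coordinates indexed by $I$ and $I'$, respectively. Then $f_0=\lim_{t\to0}(\delta_t')^{-1}f\delta_t$ is a biholomorphism of $X$ onto $X'$, and $f_0^{-1}f$ preserves every $G$-orbit.
\end{lemma}
\begin{proof}
The maps $f_t=(\delta'_t)^{-1}f\delta_t:X\to\C^n$ depend holomorphically on $t$ in the closed unit disc, since $f(X_I)=X'_{I'}$. The discs $t\mapsto f_t(p)$ have boundary in $X'$ and are constant for $p\in X_I$. By the continuity principle they all lie in $X'$. The same applies to $(f^{-1})_t$. These two families are mutually inverse for $|t|=1$, hence for $|t|\le1$.

Let $\cE=\sum_{j\in I}z_j\partial/\partial z_j$, and let $\cE'$ be the pull-back of the corresponding field on $X'$. The field $\cE'$ vanishes on $X_I$ and induces the identity on its normal bundle. So $\cE'=\cE+\sum_{d\ge1}\cE'_d$, where $\cE_d'$ collects the terms $z^\alpha\xi_\alpha$ with $\sum_{j\in I}\alpha_j=d$. Since $i\cE'\in\ft'$ has no terms of negative degree, all complex multiples of its terms of positive degree lie in $\fg$. Hence each $\cE_d'$ is tangent to all orbits.

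The curve $q(t)=f_t^{-1}f(p)$, $0\le t\le1$, satisfies $\delta_tq(t)=f^{-1}\delta_t'f(p)$. Differentiating gives $\dot q=\sum_{d\ge1}t^{d-1}\cE'_d(q)$. So $q(0)$ lies in the orbit of $q(1)=p$.
\end{proof}

Now let $D,D'$ be biholomorphic Reinhardt domains. Their envelopes of holomorphy are pseudoconvex Reinhardt domains $X,X'\subseteq\C^n$ \cite[\S1.12]{JP}. Every biholomorphism $D\to D'$ extends to a biholomorphism $f:X\to X'$, and $D$ is invariant under the resulting group $G$. Let $Z=X_{I_0}$ be the smallest $G$-invariant stratum. \emph{Among all biholomorphisms $D\to D'$, choose $f$ with $\dim Z$ minimal and, subject to this, with $\dim(T\cap T')$ maximal.}

The restriction $\varphi:Z\to Z'$ of $f$ is reduced. Otherwise $fg^{-1}$ would have a smaller invariant stratum for some $g\in G$.

For any invariant stratum $X_I$, Lemma~\ref{linear} gives another biholomorphism $f_0:D\to D'$. It agrees with $f$ on $X_I\supseteq Z$, so $Z$ remains invariant. The intersection of its two tori contains both $T\cap T'$ and the circle $\{\delta_t:|t|=1\}$. By maximality, this circle already lies in $T\cap T'$. Its action on the normal bundle of $X_I$ then shows that $f\delta_t=\delta_t'f$.

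Taking $I=I_0$, we see that $f$ is linear in $u=z_{I_0}$. Put two indices of $I_0$ in the same \emph{block} if they belong to the same sets $I$ with $X_I$ invariant. The blocks give the joint eigenspaces of the above circles. Writing $u=(u^{(1)},\dots,u^{(s)})$ in blocks and reordering the coordinates of $X'$, we obtain
\begin{equation}\label{bundle}
f(u,p)=\big(A_1(p)u^{(1)},\dots,A_s(p)u^{(s)},\varphi(p)\big),\qquad p\in Z,
\end{equation}
with $A_l(p)$ invertible. So $f$ extends to an isomorphism from the vector bundle $\cV=\C^{I_0}\times Z$ onto the corresponding bundle $\cV'$, and $G$ acts on $\cV$ by block diagonal bundle automorphisms. On every proper invariant stratum of $X$, some block vanishes.

\begin{lemma}\label{blocks}
Fix a block $l$, of size $r$. After multiplying its coordinates in $X$ and in $X'$ by constants and by monomials in the last $m$ coordinates, there are a $G$-invariant set $Z_l\subseteq Z$ and diagonal matrices $Q,Q'$ with entries $\pm1$ such that the following hold.
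\begin{itemize}
\item[(i)] For $p\in Z_l$ we have $A_l(p)^*Q'A_l(p)=\varepsilon(p)|\det A_l(p)|^{2/r}Q$ with $\varepsilon(p)=\pm1$. The $l$th block $C$ at $\varphi(p)$ of any element of $G'$ satisfies $C^*Q'C=|\det C|^{2/r}Q'$.
\item[(ii)] Let $H=U(Q')$ if $p'\in\varphi(Z_l)$, and let $H=\{C:|\det C|=1\}$ if $p'\in Z'\setminus\varphi(Z_l)$. Then $H$, acting on the $l$th block of the fibre over $p'$, keeps each point in its $G'$-orbit.
\end{itemize}
\end{lemma}
\begin{proof}
If $r=1$, take $Z_l=Z$ and $Q=Q'=1$. Let $r\ge2$, and call the coordinates of the block $u_1,\dots,u_r$. Let $\fh(p)\subseteq\mathfrak{gl}(r,\C)$ be the real Lie algebra induced on the block over $p$ by the fields of $\fg$ whose $Z$-component vanishes at $p$. It is the vertical tangent space to the $G$-orbits in the frame bundle of the block. So the algebras $\fh(p)$ are conjugated to one another by $G$, and to the algebras $\fh'(\varphi(p))$ by $A_l$.

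The fields of a root either act diagonally on this block or have the form
\begin{equation}\label{arrow}
e^{i\theta}c\,\chi\,u_i\,\partial/\partial u_j+e^{-i\theta}\tilde c\,\chi^{-1}u_j\,\partial/\partial u_i,\qquad i\neq j,
\end{equation}
where $\chi$ is a Laurent monomial in the coordinates of $Z$. Since $\fh(p)$ contains the imaginary diagonal matrices, $\fs(p)=[\fh(p),\fh(p)]$ is generated by the values at $p$ of the fields \eqref{arrow}. These fix the base and the other blocks. Hence $\exp\fs(p)$ keeps each point of the fibre in its $G$-orbit.

The algebra $\fh(p)$ is irreducible on $\C^r$. Indeed, an invariant complex subspace $W$ is a coordinate subspace, and so are its images under $G$. By connectedness these images equal $W$. If $0\neq W\ne\C^r$, take a point of $X$ over $p$ with $u^{(l)}\in W$ and all blocks nonzero. Its orbit lies in a coordinate hyperplane, hence in a proper invariant stratum. This is impossible.

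Thus $\fh(p)+i\fh(p)$ is irreducible and contains all diagonal matrices, so it equals $\mathfrak{gl}(r,\C)$. Since $\mathfrak{sl}(r,\C)$ is simple, $\fs(p)$ is either $\mathfrak{sl}(r,\C)$ or a real form of it. Let $Z_l$ be the set where it is a real form. A real form is its own normalizer, so it then contains the traceless imaginary diagonal matrices. Its conjugation differs from $M\mapsto-M^*$ by an automorphism fixing the diagonal pointwise, that is, by conjugation with a diagonal matrix. So it is $\su(Q_0)$ for a nondegenerate diagonal Hermitian form $Q_0$.

If $Z_l$ is empty we are done. Otherwise fix $p_0\in Z_l$. For each $j\ge2$, choose a family \eqref{arrow} with $i=1$ that is nonzero at $p_0$. As its values lie in $\su(Q_0)$, both $c$ and $\tilde c$ are nonzero. So $\chi^{\pm1}$ are holomorphic, and $\chi$ is a monomial in $w$. Replacing $u_j$ by $u_j/\chi$ makes these fields independent of $p$. After a dilation they generate $\su(Q)$, with $Q$ diagonal with entries $\pm1$. Hence $\fs(p)=\su(Q)$ on all of $Z_l$. Similarly $\fs'=\su(Q')$ on $\varphi(Z_l)$.

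Now (ii) follows, because $\exp\fs'(p')$ and the unimodular scalars generate $H$. Part (i) follows from Schur's lemma and comparison of determinants. The sign for $C$ is positive because $G'$ is path connected.
\end{proof}

\begin{theorem}\label{main}
Biholomorphic Reinhardt domains $D,D'\subseteq\C^n$ are algebraically equivalent. With the coordinates ordered as in Section~2 for the envelopes, the equivalence can be taken of the form
\begin{equation}\label{normal}
z\longmapsto\big(c_1w^{b_1}z_{\sigma(1)},\dots,c_kw^{b_k}z_{\sigma(k)},\ c_{k+1}w^{b_{k+1}},\dots,c_nw^{b_n}\big),
\end{equation}
where $\sigma$ is a permutation and $(b_{k+1},\dots,b_n)\in GL(m,\Z)$. If $0\in D$, then $m=0$, and this map permutes and dilates the coordinates.
\end{theorem}
\begin{proof}
Take $f$ as in \eqref{bundle}, with the coordinates of Lemma~\ref{blocks}. Consider the biholomorphism
\[
\hat f:Z\times(\C^*)^s\to Z'\times(\C^*)^s,\qquad\hat f(p,t)=\big(\varphi(p),(t_l\det A_l(p))_l\big).
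\]
Its group is the image of $G$ acting through determinants. Torus-invariant analytic subsets of $Z\times(\C^*)^s$ come from $Z$, so $\hat f$ is reduced because $\varphi$ is.

By Theorem~\ref{reduced}, $Z=\C^{k_0}\times B$ for some $k_0$, and each $Z_l$ has the form $\C^{k_0}\times B_l$ with $B_l$ rotation invariant. Write $\det A_l(0,w)=w^{d_l}e^{h_l(w)}$, and let $\kappa_l$ be the real part of the constant coefficient of $h_l$. The theorem also gives a monomial biholomorphism $\mu_Z:Z\to Z'$ with the following property. For each $p\in Z$, with last coordinates $w$, some $g'\in G'$ maps $\varphi(p)$ to $\mu_Z(p)$, and its blocks $C_l$ at $\varphi(p)$ satisfy
\begin{equation}\label{det}
\det(C_lA_l(p))=e^{\kappa_l}w^{d_l},\qquad l=1,\dots,s.
\end{equation}

We next replace $A_l$ by a monomial matrix. Let $r$ be the size of the block, and expand
\[
\tilde A(w)=e^{-h_l(w)/r}A_l(0,w)=\sum_\beta M_\beta w^\beta,\qquad\det\tilde A=w^{d_l}.
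\]
The sign $\varepsilon$ of Lemma~\ref{blocks} is continuous on $Z_l$, so it depends only on $x=\Log w$. On the torus over $x\in\Log B_l$ we have
\[
\tilde A^{-1}=\varepsilon(x)e^{-2d_l(x)/r}Q\tilde A^*Q'=\sum_\beta\varepsilon(x)\,e^{2\beta(x)-2d_l(x)/r}\,QM_\beta^*Q'\,w^{-\beta}.
\]
But $\tilde A^{-1}$ is holomorphic on $B$, so its Laurent coefficients do not depend on $x$. Hence $\varepsilon$ is constant on $\Log B_l$, and so is $\beta-d_l/r$ whenever $M_\beta\ne0$.

Expanding the determinant, we find $\beta_1,\dots,\beta_r$ with $M_{\beta_j}\ne0$ and $\sum\beta_j=d_l$. Let $\omega_j$ be the value of $\beta_j-d_l/r$ on $\Log B_l$, so that $\sum\omega_j=0$. By Sylvester's law of inertia there is a permutation matrix $\Pi$ with $\Pi^*Q'\Pi=\varepsilon Q$. If $B_l$ is empty, take instead $\omega_j=0$ and $\Pi$ the identity. Define
\[
N_l(w)=e^{\kappa_l/r}\,\Pi\operatorname{diag}\big(e^{-\omega_1}w^{\beta_1},\dots,e^{-\omega_r}w^{\beta_r}\big).
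\]
Then
\begin{equation}\label{N}
|\det N_l|=e^{\kappa_l}|w^{d_l}|\ \text{ on }B,\qquad N_l^*Q'N_l=\varepsilon|\det N_l|^{2/r}Q\ \text{ on }B_l.
\end{equation}

The map
\[
\mu(u,p)=\big(N_1(w)u^{(1)},\dots,N_s(w)u^{(s)},\mu_Z(p)\big)
\]
is a biholomorphism $\cV\to\cV'$ of the form \eqref{normal}. Given $(u,p)$, take $g'$ as in \eqref{det}. The points $\mu(u,p)$ and $g'f(u,p)$ lie in the same fibre, and their $l$th blocks differ by the matrix $N_l(w)(C_lA_l(p))^{-1}$. By \eqref{det} and \eqref{N}, its determinant has modulus one. If $p\in Z_l$, equivalently $\mu_Z(p)\in\varphi(Z_l)$, it belongs to $U(Q')$ by Lemma~\ref{blocks}(i) and \eqref{N}. Lemma~\ref{blocks}(ii) now gives
\[
\mu(q)\in f(Gq)\qquad\text{for all }q\in\cV.
\]
Both $D$ and $\cV\setminus D$ are $G$-invariant. Hence $\mu(D)\subseteq D'$ and $\mu(\cV\setminus D)\subseteq\cV'\setminus D'$, so $\mu(D)=D'$. The coordinate changes of Lemma~\ref{blocks} also have the form \eqref{normal}, which completes the proof.
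\end{proof}

The domains in the following examples are neither hyperbolic nor pseudoconvex.

\begin{example}
(i) Let $n\ge2$, and let $K_1,K_2\subset\R^n$ be nonempty compact sets with connected complements. The domains $(\C^*)^n\setminus\Log^{-1}(K_i)$ are biholomorphic if and only if $K_2=AK_1+c$ for some $A\in GL(n,\Z)$ and $c\in\R^n$.

(ii) For $t\ge1$, let
\[
D_t=(\C^2\times\C^*)\setminus\{(u,w):\|u\|=1,\ |w|\in\{1,t\}\}.
\]
The group $\Aut(D_1)$ is infinite-dimensional: it contains $(u,w)\mapsto(A(w)u,w)$ for every holomorphic $A:\C^*\to GL(2,\C)$ that is unitary on the unit circle. A map \eqref{normal} sends $w$ to $cw^{\pm1}$, so no two of the domains $D_t$ are biholomorphic.
\end{example}

\subsection{On torus actions}
We use the standardization theorem of Barrett, Bedford and Dadok \cite{BBD}; see also \cite{KS}. Let $M$ be a connected, holomorphically separable complex manifold of dimension $n$ with a smooth envelope of holomorphy. The theorem says that, for every effective continuous action of $\T^n$ on $M$ by biholomorphisms, there is a biholomorphism of $M$ onto a Reinhardt domain in $\C^n$ carrying the image of the action onto the rotation group. Its hypotheses hold for connected Stein manifolds and for Reinhardt domains.

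\begin{theorem}\label{conj}
For such a manifold $M$, any two effective continuous actions of $\T^n$ by biholomorphisms have conjugate images in $\Aut(M)$.
\end{theorem}
\begin{proof}
Let $F_i:M\to D_i$, $i=1,2$, standardize the two actions. Theorem~\ref{main} gives a monomial biholomorphism $\mu:D_1\to D_2$. Monomial maps normalize the rotation group, so $F_2^{-1}\mu F_1$ conjugates the first image onto the second.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADS} H. Ahmed, B. K. Das and C. K. Sahu, \emph{Isometric rigidity of complete Pick algebras on monomial varieties}, arXiv:2610.10765.
\bibitem{BBD} D. E. Barrett, E. Bedford and J. Dadok, \emph{$T^n$-actions on holomorphically separable complex manifolds}, Math. Z. 202 (1989), 65--82.
\bibitem{Be} E. Bedford, \emph{Holomorphic mapping of products of annuli in $\C^n$}, Pacific J. Math. 87 (1980), 271--281.
\bibitem{BKU} R. Braun, W. Kaup and H. Upmeier, \emph{On the automorphisms of circular and Reinhardt domains in complex Banach spaces}, Manuscripta Math. 25 (1978), 97--133.
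\bibitem{DRS} K. R. Davidson, C. Ramsey and O. M. Shalit, \emph{The isomorphism problem for some universal operator algebras}, Adv. Math. 228 (2011), 167--218.
\bibitem{De} M. Demazure, \emph{Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona}, Ann. Sci. \'Ecole Norm. Sup. (4) 3 (1970), 507--588.
\bibitem{Gu} V. Guillemin, \emph{Kaehler structures on toric varieties}, J. Differential Geom. 40 (1994), 285--309.
\bibitem{HKN} C. Hayashida, J. Kamimoto and Ninh Van Thu, \emph{On horn-shaped Reinhardt domains}, arXiv:2610.17527.
\bibitem{JP} M. Jarnicki and P. Pflug, \emph{First Steps in Several Complex Variables: Reinhardt Domains}, European Mathematical Society, 2008.
\bibitem{KS} A. Kodama and S. Shimizu, \emph{A group-theoretic characterization of the space obtained by omitting the coordinate hyperplanes from the complex Euclidean space}, Osaka J. Math. 41 (2004), 85--95.
\bibitem{Kr} N. G. Kruzhilin, \emph{Holomorphic automorphisms of hyperbolic Reinhardt domains}, Math. USSR-Izv. 32 (1989), 15--38.
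\bibitem{Na} T. Nagano, \emph{Linear differential systems with singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan 18 (1966), 398--404.
\bibitem{Re} K. Reinhardt, \emph{\"Uber Abbildungen durch analytische Funktionen zweier Ver\"anderlichen}, Math. Ann. 83 (1921), 211--255.
\bibitem{Sh1} S. Shimizu, \emph{Automorphisms and equivalence of bounded Reinhardt domains not containing the origin}, Tohoku Math. J. 40 (1988), 119--152.
\bibitem{Sh2} S. Shimizu, \emph{Holomorphic equivalence problem for a certain class of unbounded Reinhardt domains in $\C^2$}, Osaka J. Math. 28 (1991), 609--621.
\bibitem{Sh3} S. Shimizu, \emph{Holomorphic equivalence problem for Reinhardt domains and the conjugacy of torus actions}, Tohoku Math. J. 68 (2016), 273--291.
\bibitem{So} P. A. Soldatkin, \emph{Holomorphic equivalence of Reinhardt domains in $\C^2$}, Izv. Math. 66 (2002), 1271--1304.
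\bibitem{Su} T. Sunada, \emph{Holomorphic equivalence problem for bounded Reinhardt domains}, Math. Ann. 235 (1978), 111--128.
\bibitem{Sus} H. J. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. 180 (1973), 171--188.
\bibitem{Th} P. Thullen, \emph{Zu den Abbildungen durch analytische Funktionen mehrerer komplexer Ver\"anderlichen. Die Invarianz des Mittelpunktes von Kreisk\"orpern}, Math. Ann. 104 (1931), 244--259.
\end{thebibliography}
\end{document}
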